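\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{op}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title[Matroids and volume polynomials]
{A matroid polynomial that is not \\ a volume polynomial over any field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

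\begin{abstract}
A \emph{volume polynomial} is a limit of polynomials which record the
intersection numbers of nef divisors on projective varieties.  Basis
generating polynomials of realizable matroids are of this kind, and a
conjecture of Eur and Huh (2020) predicts the same for all matroids.
The classical proofs of non-realizability do not bear on this, as they do
not survive the passage to the limit.

We show that the conjecture fails over every field.  For each $d\ge 4$, we
construct a matroid of rank~$d$ whose basis generating polynomial is not a
volume polynomial in any characteristic.  The obstruction is an incidence
bound for lines in matroids.  To prove it, we use the near-equality cases of
the Hodge index inequality to run the polynomial method on varieties that
are known only through approximate intersection numbers.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

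\subsection{Foreword}\label{ss:intro-for}
Many inequalities for matroids were found in two steps.  For realizable
matroids, the numbers in question turn out to be intersection numbers on a
projective variety, and the inequality comes from the Hodge index theorem.
A combinatorial argument then removes the assumption of realizability,
see e.g.\ \cite{Huh22}.

One may wonder if the second step is really needed.  A non-strict
homogeneous inequality is preserved under rescaling and under limits.  It
would thus be enough to have, for each matroid, a \emph{sequence} of
varieties whose rescaled intersection numbers converge to the right values.
This is a much weaker requirement than realizability.  The varieties can be
arbitrarily complicated, and none of the dependencies of the matroid has to
hold on any of them.

In this paper we prove that such sequences do not always exist, regardless
of the ground field.

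\subsection{The realization problem}\label{ss:intro-problem}
Let $\kk$ be an algebraically closed field.  Let $X$ be an irreducible
projective variety over~$\kk$ of dimension~$d$, and let $D_1,\ldots,D_n$ be
nef $\RR$-divisors on~$X$.  Consider the polynomial
\begin{equation}\label{eq:vol}
\frac{1}{d!}\,\bigl(w_1D_1+\ldots+w_nD_n\bigr)^d \ \in \ \RR[w_1,\ldots,w_n].
\end{equation}
A \emph{volume polynomial over~$\kk$} is a coefficientwise limit of
polynomials~\eqref{eq:vol}, with $d$ and~$n$ fixed, see \cite{Huh26,HMWX}.
For a matroid $M$ of rank~$d$ on $\{1,\ldots,n\}$, the \emph{basis
generating polynomial} is
\[
f_M \ := \ \sum_{B \text{ basis of } M} \ \prod_{i\in B} w_i\,.
\]
If $M$ is realizable over~$\kk$, then $f_M$ is a volume polynomial
over~$\kk$, see \cite{HW17}.  For every matroid, $f_M$ is \emph{Lorentzian}
\cite{AOV21,BH20}, so it satisfies the Hodge index inequalities that hold
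for volume polynomials.

\begin{question}\label{q:main}
Is $f_M$ a volume polynomial for every matroid~$M$?
\end{question}

Eur and Huh conjectured a positive answer, in the more general setting of
morphisms of matroids \cite[\S5]{EH20}.  We take the question in its
weakest form, where the field is allowed to depend on the matroid.  Even in
this form, a positive answer would carry every closed inequality valid for
volume polynomials in all characteristics over to all matroids,
cf.~\S\ref{ss:finrem-corr}.

\subsection{Main result}\label{ss:intro-main}
Denote by $\cV$ the set of limits of polynomials~\eqref{eq:vol}, where now
the field may also change along the sequence.  In particular, $\cV$ contains
the volume polynomials over every field.

\begin{thm}[main theorem]\label{t:main}
For every $d\ge 4$, there is a matroid $M$ of rank~$d$ such that
$f_M\notin\cV$.  In particular, $f_M$ is not a volume polynomial over any
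field.
\end{thm}

Lorentzian polynomials outside of~$\cV$ have been known since
\cite{Huh22}, see~\S\ref{ss:hist-vol}.  We know of no earlier obstruction
which applies to a basis generating polynomial in every characteristic.

The theorem has a down-to-earth meaning.  Let $Y\subseteq(\PP^1)^n$ be an
irreducible variety of dimension~$d$.  For a $d$-subset
$S\subseteq\{1,\ldots,n\}$, let $\deg_S(Y)$ be the degree of the projection
$Y\to(\PP^1)^S$, taken to be zero when the projection is not onto.  Write
$\chi_M(S)=1$ if $S$ is a basis of~$M$, and $\chi_M(S)=0$ otherwise.

\begin{cor}[multidegrees]\label{c:multi}
Let $M$ be as in Theorem~\ref{t:main}.  There is $\varepsilon>0$, such that
\[
\max_{|S|=d}\ \bigl|\,\la\,\deg_S(Y)-\chi_M(S)\,\bigr| \ > \ \varepsilon
\]
for all $\la>0$ and all irreducible $Y\subseteq(\PP^1)^n$ of dimension~$d$,
over all algebraically closed fields.
\end{cor}

The conjecture of Eur and Huh also covers the polynomial behind Mason's
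ultra-log-concave inequality, which corresponds to the morphism onto a
matroid of rank zero.  This case fails as well.

\begin{cor}[independent sets]\label{c:indep}
Let $M$ be as in Theorem~\ref{t:main}.  Then
\[
g_M \ := \ \sum_{I \text{ independent in } M} w_0^{\,n-|I|}\,\prod_{i\in I}w_i
\]
is not a volume polynomial over any field.
\end{cor}

\subsection{Percolation of lines}\label{ss:intro-perc}
We deduce Theorem~\ref{t:main} from an incidence bound.  Let $N$ be a simple
matroid of rank~$4$, and let $\cF$ be the set of its nonempty flats.  Flats
of rank $1$, $2$ and~$3$ are called \emph{points}, \emph{lines} and
\emph{planes}.  For $F_1,\ldots,F_4\in\cF$, not necessarily distinct, define
the \emph{Hall--Rado number}
\begin{equation}\label{eq:HR}
\delta(F_1,F_2,F_3,F_4) \ := \
\begin{cases}
\,1 & \text{if } \ \rk\bigl(\bigcup_{i\in I}F_i\bigr)\ge|I| \
      \text{ for all } \ I\subseteq\{1,2,3,4\},\\
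\,0 & \text{otherwise.}
\end{cases}
\end{equation}

\begin{definition}\label{d:model}
A \emph{numerical model} of $N$ is a sequence of irreducible projective
fourfolds $X_\nu$ over algebraically closed fields~$\kk_\nu$, each with nef
$\RR$-divisors $(D_{F,\nu})_{F\in\cF}$, such that
\[
\lim_{\nu\to\infty} \ D_{F_1,\nu}\cdot D_{F_2,\nu}\cdot D_{F_3,\nu}\cdot D_{F_4,\nu}
\ = \ \delta(F_1,F_2,F_3,F_4)
\]
for all $F_1,\ldots,F_4\in\cF$.
\end{definition}

Realizable matroids have numerical models, see~\S\ref{ss:red-real}.
Now fix an integer $k\ge1$ and a set $\cL_0$ of lines of~$N$.  The
\emph{$k$-percolation} starting at $\cL_0$ is the sequence
$\cL_0\subseteq\cL_1\subseteq\ldots$ defined by the following rule:
$\cL_{i+1}$ consists of $\cL_i$ and of all lines which lie in $k$ distinct
planes, each containing a line of~$\cL_i$.  We call a set of lines
\emph{$k$-abundant} if there are $2k^2$ points of~$N$, each lying on at
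least $2k^2$ lines of this set.

\begin{thm}[percolation bound]\label{t:perc}
Let $N$ be a simple matroid of rank~$4$ which has a numerical model, and let
$\cL_0\subseteq\cL_1\subseteq\ldots$ be a $k$-percolation in~$N$.  If
$\cL_j$ is $k$-abundant, then
\[
|\cL_0| \ \ge \ \frac{k^2}{32\,(j+2)^2}\,.
\]
\end{thm}

The exponent of $k$ is best possible, see~\S\ref{ss:ex-proj}.  The matroid
axioms alone give no such bound.  In~\S\ref{ss:ex-sparse} we present a
sparse paving matroid in which $k$ lines percolate to a $k$-abundant set in
two steps.  The matroid in Theorem~\ref{t:main} is obtained by placing many
generic elements on the flats of this example.

\subsection{Paper structure}\label{ss:intro-structure}
Section~\ref{s:hist} reviews earlier work and the origins of our tools.
Section~\ref{s:def} fixes the notation and states the results we quote.  In
Section~\ref{s:red}, we pass from basis generating polynomials to numerical
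models.  The next three sections extract geometry from the intersection
numbers: we construct base divisors in Section~\ref{s:base}, treat
near-equality in the Hodge index inequality in Section~\ref{s:hodge}, and
prove the key Pencil Lemma~\ref{l:pencil} in Section~\ref{s:pencil}.
Theorem~\ref{t:perc} is proved in Section~\ref{s:perc}.
Section~\ref{s:ex} contains the examples, followed by the proofs of
Theorem~\ref{t:main} and its corollaries.  Open problems are collected in
Section~\ref{s:finrem}.

\section{Background}\label{s:hist}

\subsection{Volume polynomials}\label{ss:hist-vol}
Volume polynomials are Lorentzian \cite[Thm~4.6]{BH20}.  The converse holds
for polynomials in two variables \cite{She60,Huh12}, and for polynomials of
degree two \cite{HHMWW}.  It fails in general: Huh \cite{Huh22} found a
Lorentzian cubic in three variables which violates the \emph{reverse
Khovanskii--Teissier inequality} \cite{LX17,JL23}.  Huh, Micha{\l}ek, Wang
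and Xiao \cite{HMWX} recently gave a much larger family of inequalities of
this type, together with further examples.  We refer to \cite{Huh26} for a
survey, and to \cite{GHMSW} for the operations which preserve volume
polynomials.

\subsection{Exact and approximate realizations}\label{ss:hist-exact}
For an irreducible variety $Y\subseteq(\PP^1)^n$, the sets $S$ with
$\deg_S(Y)>0$ are the bases of an algebraic matroid, see
\cite{CCLMZ,GHMSW}.  Ingleton and Main \cite{IM75} proved that the V\'amos
matroid is not algebraic.  Thus, its basis generating polynomial is not
proportional to the multidegree of any such~$Y$.  Their proof depends on the
exact vanishing of five of the degrees.  It gives no information when these
five are merely small compared to the rest, since the algebraic matroid
of~$Y$ is then uniform.

Limits of irreducible cycles were studied by Babaee and Huh \cite{BH17}.
They found a tropical surface which cannot be approximated, because its
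intersection form has too many positive eigenvalues.  For $f_M$ this kind of
obstruction is ruled out by the Lorentzian property.

The numbers~\eqref{eq:HR} are well known in this area.  They appear as the
multidegrees of images of linear projections \cite{Li18}, and as
intersection numbers in the Chow rings of matroids and polymatroids, see
\cite{EL24} and references therein.

\subsection{The polynomial method}\label{ss:hist-poly}
For realizable matroids, Theorem~\ref{t:perc} is a routine application of
the method introduced by Dvir \cite{Dvir09} and developed by Guth and Katz
\cite{GK10}, in the version with multiplicities \cite{DKSS13}.  One finds a
hypersurface by counting dimensions, and then propagates its vanishing along
lines.  Guth and Suk \cite{GS15} showed that incidence bounds obtained in
this way can fail for general matroids.  Our contribution is to show that
the method still works for numerical models, where there are no lines to
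propagate along.

\subsection{Other tools}\label{ss:hist-tools}
The proof of Lemma~\ref{l:base} follows the method of \emph{inner parallel
bodies}, as in Diskant's inequality \cite{Dis73}.  This method was brought
to algebraic geometry by Boucksom, Favre and Jonsson \cite{BFJ09}, and
extended to all characteristics by Cutkosky \cite{Cut15}.  The restriction
step in it is taken from the standard proof of Siu's bigness criterion
\cite[\S2.2]{Laz04}.  In Section~\ref{s:pencil}, we split a difference of
two divisors into its positive and negative parts.  This device goes back to
Zariski's work on surfaces \cite{Zar62}.

\section{Notations and definitions}\label{s:def}

\subsection{Matroids}\label{ss:def-mat}
We write $[n]=\{1,\ldots,n\}$, and follow \cite{Oxl11} for the matroid
terminology.  Two standard constructions are needed.

First, let $(A_x)_{x\in J}$ be a finite family of subsets of the ground set
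of a matroid~$N$.  The sets $I\subseteq J$ for which $(A_x)_{x\in I}$ has an
independent transversal in~$N$ are the independent sets of a matroid on~$J$,
called the \emph{induced matroid}.  By \emph{Rado's theorem}, $I$ is
independent if and only if $\rk\bigl(\bigcup_{x\in I'}A_x\bigr)\ge|I'|$ for
all $I'\subseteq I$, see \cite[\S11.2]{Oxl11}.

Second, consider a family of $4$-subsets of a set with at least five
elements, any two of which share at most two elements.  The remaining
$4$-subsets are the bases of a matroid of rank~$4$, called \emph{sparse
paving}.  In this matroid all triples are independent, all pairs are lines,
and the members of the family are planes.

\subsection{Divisors}\label{ss:def-div}
All varieties are integral and projective over an algebraically closed
field of arbitrary characteristic.  Let $X$ be a smooth variety of
dimension~$n$.  From this point on, a \emph{divisor} on~$X$ means a
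$\QQ$-divisor unless stated otherwise, and $\sim$ denotes $\QQ$-linear
equivalence.  We write $D\le D'$ if $D'-D$ is effective, and $D\preceq D'$
if $D'-D\sim E$ for some effective~$E$.  The maximum and the minimum of
divisors are taken coefficientwise, and $D_+:=\max(D,0)$.

Intersection numbers are written as products.  The product of an effective
divisor with $n-1$ nef divisors is nonnegative.  If $E$ and $E'$ are
effective and have no common component, then they meet in an effective
cycle, so
\begin{equation}\label{eq:proper}
E\cdot E'\cdot A_1\cdots A_{n-2} \ \ge \ 0
\qquad\text{for all ample } A_1,\ldots,A_{n-2}\,.
\end{equation}
We call a divisor $P$ \emph{mobile} if it is effective, and
\begin{equation}\label{eq:mobile}
P\cdot E\cdot A_1\cdots A_{n-2} \ \ge \ 0
\end{equation}
for all effective $E$ and all ample $A_1,\ldots,A_{n-2}$.

The \emph{volume} of a divisor $D$ is
\[
\vol_X(D) \ := \ \lim_{m\to\infty} \ \frac{h^0(X,mD)}{m^n/n!}\,,
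\]
where $m$ runs over sufficiently divisible integers.  The limit exists in
every characteristic \cite{Tak07,LM09}, and equals $D^n$ when $D$ is ample.
A divisor is \emph{big} if its volume is positive.  Clearly, $D\succeq0$ for
every big~$D$.

\subsection{Results from algebraic geometry}\label{ss:def-AG}
We use the following five theorems.  Each of them holds in all
characteristics.

\smallskip
\noindent
\emph{Bertini's theorem} \cite[Thm~II.8.18]{Har77}, \cite{Jou83}.
On a variety of dimension at least~$2$, a general member of a very ample
linear system is integral.  It is smooth if the variety is smooth.

\smallskip
\noindent
\emph{Alterations} \cite{dJ96}.
For every variety $X$, there is a smooth variety $X'$ and a surjective
generically finite morphism $X'\to X$.

\smallskip
\noindent
\emph{Hodge index theorem.}
Let $A,B,H$ be ample divisors on a smooth fourfold.  Then, for every
divisor~$D$,
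\begin{equation}\label{eq:Hodge}
D\cdot H\cdot A\cdot B=0 \quad\Longrightarrow\quad D^2\cdot A\cdot B\le0.
\end{equation}
This is \cite[Thm~V.1.9]{Har77} for a smooth surface cut out by multiples of
$A$ and~$B$.

\smallskip
\noindent
\emph{Khovanskii--Teissier inequality} \cite[\S1.6]{Laz04}, \cite{Cut15}.
For nef $\QQ$-Cartier divisors $A$ and $H$ on a variety of dimension~$n$,
\begin{equation}\label{eq:KT}
(A\cdot H^{n-1})^n \ \ge \ (A^n)\,(H^n)^{n-1}.
\end{equation}

\smallskip
\noindent
\emph{Fujita approximation} \cite{Fuj94,Tak07}.
Let $D$ be a big divisor on~$X$, and let $\eta>0$.  Then there is a
birational morphism $\pi:Y\to X$ from a variety~$Y$, such that
$\pi^*D\sim A+E$, where $A$ is an ample and $E$ is an effective
$\QQ$-Cartier divisor, and $A^n\ge\vol_X(D)-\eta$.

\smallskip

The last two theorems enter only through the following consequence.

\begin{lemma}\label{l:mobile}
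Let $H$ be an ample and $D$ be a big divisor on a smooth variety $X$ of
dimension $n\ge2$.  For every $\eta>0$, there is a mobile divisor
$P\preceq D$ such that
\[
(P\cdot H^{n-1})^n \ \ge \ \bigl(\vol_X(D)-\eta\bigr)\,(H^n)^{n-1}.
\]
In particular, $D\cdot H^{n-1}\ge0$ and
$(D\cdot H^{n-1})^n\ge\vol_X(D)\,(H^n)^{n-1}$.
\end{lemma}

\begin{proof}
Take a Fujita approximation with $A$ effective, and let $P:=\pi_*A$.  Then
$P$ is effective and $D-P\sim\pi_*E$, so $P\preceq D$.  By the projection
formula,
\[
P\cdot D_1\cdots D_{n-1} \ = \ A\cdot\pi^*D_1\cdots\pi^*D_{n-1}
\]
for all divisors $D_i$ on~$X$.  Pullbacks of effective divisors are
effective, and pullbacks of ample divisors are nef.  This
gives~\eqref{eq:mobile}, and the inequality follows from~\eqref{eq:KT}
on~$Y$.  For the last part, use $D\cdot H^{n-1}\ge P\cdot H^{n-1}\ge0$, and
let $\eta\to0$.
\end{proof}

\section{Reduction to numerical models}\label{s:red}

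\subsection{Generic elements on flats}\label{ss:red-gen}
Let $N$ be a simple matroid of rank~$4$, and let $m\ge4$.  Denote by
$N^{[m]}$ the matroid on $\cF\times[m]$ induced by the sets $A_{(F,i)}:=F$.
It has rank~$4$.  By Rado's theorem, four distinct elements
$(F_1,i_1),\ldots,(F_4,i_4)$ form a basis if and only if
$\delta(F_1,F_2,F_3,F_4)=1$.

\begin{lemma}\label{l:red}
Suppose that the basis generating polynomial of $N^{[m]}$ lies in~$\cV$ for
infinitely many~$m$.  Then $N$ has a numerical model.
\end{lemma}

\begin{proof}
The coefficients of~\eqref{eq:vol} are the intersection numbers of the
$D_i$, divided by factorials.  Hence, for each such~$m$, there is a fourfold
$X_m$ with nef $\RR$-divisors $D_{(F,i)}$, such that every product of four
of them is within $1/m$ of~$1$ if the indices form a basis, and is within
$1/m$ of~$0$ otherwise.  Let
\[
D_F \ := \ \tfrac1m\,\bigl(D_{(F,1)}+\ldots+D_{(F,m)}\bigr).
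\]
These divisors are nef.  The product $D_{F_1}\cdots D_{F_4}$ is the average
of $D_{(F_1,i_1)}\cdots D_{(F_4,i_4)}$ over all $(i_1,\ldots,i_4)\in[m]^4$.
At most a fraction $6/m$ of these quadruples have a repeated entry.  Thus
the average is within $7/m$ of $\delta(F_1,F_2,F_3,F_4)$.
\end{proof}

\subsection{The realizable case}\label{ss:red-real}
Suppose $N$ is realizable over~$\kk$.  Choosing $m$ general vectors in the
span of each flat, we obtain a realization of~$N^{[m]}$.  By \cite{HW17} and
Lemma~\ref{l:red}, the matroid $N$ has a numerical model.

Although it is not used in the proofs, the following picture explains them.
Realize $N$ by linear forms on $\kk^4\subset\PP^4$.  Each flat $F$ defines a
linear projection $\PP^4\dashrightarrow\PP^{\rk(F)}$.  Its center $Z_F$ lies
in the hyperplane at infinity, and has dimension $3-\rk(F)$.  On a common
resolution of these maps we have $D_F=H-E_F$, where $H$ is the hyperplane
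class and $E_F$ is the preimage of~$Z_F$.  For a line $F$ of~$N$, the center
$Z_F$ is a line, and the planes $G\supset F$ give points $Z_G\in Z_F$.

If a hypersurface of degree $e$ has multiplicity at least $se$ at $k$ points
of a line, then it has multiplicity at least $(s-1/k)e$ along the whole
line.  Thus multiplicities spread along with the percolation, and drop by at
most $e/k$ in each step.  Sections~\ref{s:base}--\ref{s:pencil} recover this
statement from the intersection numbers alone.

\subsection{Setup}\label{ss:red-setup}
Until the end of Section~\ref{s:perc}, we fix a simple matroid $N$ of
rank~$4$ and a numerical model of~$N$.  We may assume that \emph{all $X_\nu$
are smooth, and all $D_{F,\nu}$ are ample $\QQ$-divisors}.  Indeed, pulling
back to an alteration of degree~$e$ and dividing the divisors by $e^{1/4}$
does not change the intersection numbers.  A nef class is a limit of ample
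rational classes, so a further small perturbation does not change the limits
in Definition~\ref{d:model}.

We omit the index~$\nu$, so that ``divisor'' and ``number'' will refer to
sequences indexed by~$\nu$.  We write $F$ in place of $D_{F,\nu}$.  The
letter $H$ denotes both the ground set of~$N$ and the corresponding divisor.
For numbers $x$ and~$y$, we write
\[
x\approx y \ \text{ if } \ \lim_{\nu\to\infty}(x-y)=0,
\qquad\quad
x\lesssim y \ \text{ if } \ \limsup_{\nu\to\infty}\,(x-y)\le0.
\]
In this notation,
\begin{equation}\label{eq:model}
F_1\cdot F_2\cdot F_3\cdot F_4 \ \approx \ \delta(F_1,F_2,F_3,F_4).
\end{equation}
Finitely many values of~$\nu$ may be discarded at any time.

\section{Base divisors}\label{s:base}

A priori, nothing relates the divisors $F$ and~$H$ apart
from~\eqref{eq:model}.  We first show that $F$ is essentially contained
in~$H$.

\begin{lemma}\label{l:base}
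Let $F$ be a line or a plane, and let $0<t<1$ be a fixed rational number.
Then $H-tF$ is big for all large~$\nu$.
\end{lemma}

\begin{proof}
Since $\rk(F)\ge2$, we have $H^4\approx H^3\cdot F\approx H^2\cdot F^2\approx1$.
For each~$\nu$, choose an integer $q$ such that $qF$ is very ample, and a
smooth integral threefold $Z\in|qF|$.

Let $D:=H-uF$, where $0\le u<1$ is rational, and let $\tau>0$ be rational.
Take $m$ sufficiently divisible, and let $r:=m\tau/q$.  The restriction
sequences for~$Z$ give
\[
h^0(X,mD)\,-\,h^0(X,mD-rZ) \ \le \ \sum_{i=0}^{r-1}h^0(Z,mD-iZ)
\ \le \ r\,h^0(Z,mD),
\]
where the second inequality holds because $\mathcal O_Z(Z)$ has a nonzero
section.  Dividing by $m^4/4!$ and letting $m\to\infty$, we get
\[
\vol_X(D)\,-\,\vol_X(D-\tau F) \ \le \ \frac{4\tau}{q}\,\vol_Z(D|_Z).
\]
By the last part of Lemma~\ref{l:mobile} applied to~$Z$,
\[
\frac1q\,\vol_Z(D|_Z) \ \le \
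\frac{\max\{0,\,D\cdot H^2\cdot F\}^3}{(H^3\cdot F)^2}
\ \approx \ (1-u)^3.
\]
Now let $\tau:=t/J$ for a fixed integer~$J$, and add these inequalities for
$u=0,\tau,\ldots,(J-1)\tau$.  Since $(1-u)^3$ is decreasing, we obtain:
\begin{align*}
\vol_X(H-tF) \ &\gtrsim \ 1-4\tau\sum_{i=0}^{J-1}(1-i\tau)^3 \\
&\ge \ 1-4\tau-4\int_0^t(1-u)^3\,du \ = \ (1-t)^4-4\tau.
\end{align*}
The right-hand side is positive when $J$ is large enough.
\end{proof}

By the lemma, there are rational numbers $t_\nu\to1$, such that $H-t_\nu F$
is big for all lines and planes~$F$.  Replacing each such divisor $F$ with
$t_\nu F$ preserves~\eqref{eq:model}.  From now on, we assume that this has
been done.  For every line or plane~$F$, we fix an effective divisor
\begin{equation}\label{eq:base}
E_F \ \sim \ H-F,
\end{equation}
and call it the \emph{base divisor} of~$F$.  These choices are made
independently of each other.

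\section{Near-equality in the Hodge index inequality}\label{s:hodge}

\subsection{Hodge seminorms}\label{ss:hodge-norm}
Let $A,B\in\cF$ be such that $\delta(A,B,H,H)=1$.  For divisors $D$
and~$D'$, define
\[
\langle D,D'\rangle_{AB} \, := \, D\cdot D'\cdot A\cdot B,
\qquad
\|D\|_{AB}^2 \, := \,
\frac{2\,\langle D,H\rangle_{AB}^2}{\langle H,H\rangle_{AB}}
\,-\,\langle D,D\rangle_{AB}\,.
\]
We drop the subscript when it is clear from the context.  Note that
$\langle H,H\rangle\approx1$.  Write $D=xH+D_0$, where
$\langle D_0,H\rangle=0$.  Then
$\|D\|^2=x^2\langle H,H\rangle-\langle D_0,D_0\rangle$.
By~\eqref{eq:Hodge}, this quadratic form is positive semidefinite, and the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|\langle D,D'\rangle| \ \le \ \|D\|\,\|D'\|.
\end{equation}
By~\eqref{eq:model}, the seminorm $\|F\|$ is bounded for every flat~$F$.

We say that $P$ is a \emph{test divisor} if $P$ is mobile and
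$P\preceq H$.  In this case $0\le\langle P,H\rangle\le\langle H,H\rangle$,
and $\langle P,P\rangle\ge0$ by~\eqref{eq:mobile}.  Therefore,
\begin{equation}\label{eq:test}
\|P\|_{AB}^2 \ \lesssim \ 2.
\end{equation}
For a line~$F$, define the \emph{residual degree}
\[
\al_P(F) \ := \ P\cdot H\cdot F^2, \qquad\text{so that}\quad
0\,\le\,\al_P(F)\,\lesssim\,1.
\]
In the picture of~\S\ref{ss:red-real}, this is the degree of~$P$ minus its
multiplicity along~$Z_F$.

\subsection{Equality cases}\label{ss:hodge-eq}
When the Hodge index inequality is nearly an equality, the two divisors in it
become interchangeable.  We need this in three instances.

\begin{lemma}[exchange lemma]\label{l:exchange}
Let $y\subset F\subset G$ be a point, a line and a plane.  Then
\begin{equation}\label{eq:null}
\|F-y\|_{HF}\,\approx\,0, \qquad \|G-F\|_{FG}\,\approx\,0, \qquad
\|G-F\|_{GG}\,\approx\,0.
\end{equation}
Consequently, for every test divisor $P$ and every line $F'\subset G$,
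\begin{equation}\label{eq:exchange}
P\cdot H\cdot y\cdot F \ \approx \ \al_P(F)
\qquad\text{and}\qquad
P\cdot G\cdot F^2 \ \lesssim \ \al_P(F').
\end{equation}
\end{lemma}

\begin{proof}
Let $(A,B;C,C')$ be one of $(H,F;F,y)$, $(F,G;G,F)$ and $(G,G;G,F)$.  In
each case, we read off from~\eqref{eq:HR} that
\[
\delta(A,B,H,H)\,=\,\delta(A,B,C,H)\,=\,\delta(A,B,C',H)\,=\,1.
\]
We also have
\[
\delta(A,B,C,C)\,=\,\delta(A,B,C,C')\,=\,\delta(A,B,C',C')\,=\,0.
\]
Indeed, in the first case three of the four flats lie in the line~$F$, and
in the other two cases all four lie in the plane~$G$.  Thus
$\langle C-C',H\rangle_{AB}\approx0$ and
$\langle C-C',C-C'\rangle_{AB}\approx0$, which proves~\eqref{eq:null}.

By \eqref{eq:CS} and~\eqref{eq:test}, we have
$\langle P,C-C'\rangle_{AB}\approx0$.  The first case is the first relation
in~\eqref{eq:exchange}.  The other two cases give
\[
P\cdot G\cdot F^2 \ \approx \ P\cdot G^2\cdot F \ \approx \ P\cdot G^3.
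\]
The same holds with $F'$ in place of~$F$.  Hence
\[
P\cdot G\cdot F^2 \ \approx \ P\cdot G\cdot(F')^2
\ = \ \al_P(F')\,-\,P\cdot E_G\cdot(F')^2 \ \le \ \al_P(F'),
\]
where the last two steps use \eqref{eq:base} and~\eqref{eq:mobile}.
\end{proof}

\subsection{Averaging}\label{ss:hodge-avg}
The next lemma says that a mobile divisor cannot have a large multiplicity
along all lines of an abundant set.

\begin{lemma}[averaging lemma]\label{l:avg}
Let $\cL$ be a $k$-abundant set of lines, and let $P$ be a test divisor.
Then
\[
P\cdot H^3 \ \lesssim \ \max_{F\in\cL}\,\al_P(F)\,+\,\frac2k\,.
\]
\end{lemma}

\begin{proof}
Let $K:=2k^2$.  Suppose that $\delta(A,B,H,H)=1$, and that flats
$C_1,\ldots,C_K$ satisfy
\begin{equation}\label{eq:star}
\langle C_a,H\rangle_{AB}\approx1, \qquad
\langle C_a,C_a\rangle_{AB}\approx0, \qquad
\langle C_a,C_b\rangle_{AB}\approx1 \quad (a\ne b).
\end{equation}
Let $D:=H-\frac1K(C_1+\ldots+C_K)$.  Then $\langle D,H\rangle\approx0$ and
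$\langle D,D\rangle\approx-1/K$, so $\|D\|^2\approx1/K$.  By \eqref{eq:CS}
and~\eqref{eq:test}, we get $\langle P,D\rangle\lesssim\sqrt{2/K}=1/k$.
In other words,
\begin{equation}\label{eq:avg}
\langle P,H\rangle_{AB} \ \lesssim \
\frac1K\sum_{a=1}^K\langle P,C_a\rangle_{AB}\,+\,\frac1k\,.
\end{equation}

Take distinct points $y_1,\ldots,y_K$, and for each~$a$ take distinct lines
$T_{a1},\ldots,T_{aK}\in\cL$ through~$y_a$.  The points
satisfy~\eqref{eq:star} with $(A,B)=(H,H)$.  For a fixed~$a$, the lines
$T_{ab}$ satisfy~\eqref{eq:star} with $(A,B)=(H,y_a)$, because
$y_a\cup T_{ab}$ has rank~$2$, while the union of two of these lines has
rank~$3$.  Applying~\eqref{eq:avg} twice, we obtain
\[
P\cdot H^3 \ \lesssim \ \frac1K\sum_a P\cdot H^2\cdot y_a\,+\,\frac1k
\ \lesssim \ \frac1{K^2}\sum_{a,b}P\cdot H\cdot y_a\cdot T_{ab}\,+\,\frac2k\,.
\]
The result now follows from the first relation in~\eqref{eq:exchange}.
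\end{proof}

\section{Pencils of planes}\label{s:pencil}

In this section we bound the loss in one step of the percolation.

\begin{lemma}[pencil lemma]\label{l:pencil}
Let $G_1,\ldots,G_k$ be distinct planes through a line~$F$, and let
$F_i\subset G_i$ be lines.  Then, for every test divisor~$P$,
\[
\al_P(F) \ \lesssim \ \frac1k\sum_{i=1}^k\al_P(F_i)\,+\,\frac1k\,.
\]
\end{lemma}

The averaging argument of~\S\ref{ss:hodge-avg} would give this with an error
term of order $k^{-1/2}$, which is too weak for our purposes.  To do better,
we show that the base divisors $E_{G_i}$ behave like distinct points on a
line: they are almost contained in~$E_F$, and are almost disjoint.

\subsection{Two properties of base divisors}\label{ss:pencil-two}
Both lemmas below rest on~\eqref{eq:proper}.

\begin{lemma}[containment]\label{l:contain}
Let $F\subset G$ be a line and a plane, and let $R:=(E_G-E_F)_+$.  Then
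$\|R\|_{FF}\approx0$.
\end{lemma}

\begin{proof}
Let $R':=(E_F-E_G)_+$.  The divisors $R$ and $R'$ are effective, have no
common component, and $R'-R\sim G-F$.

Consider either of the forms $\langle\cdot,\cdot\rangle_{FG}$ and
$\langle\cdot,\cdot\rangle_{FF}$.  For both of them,
$\langle H,H\rangle\approx\langle G,H\rangle\approx1$.  Since
$0\le R\le E_G$, we have
\[
0 \ \le \ \langle R,H\rangle \ \le \ \langle H-G,H\rangle \ \approx \ 0.
\]
By~\eqref{eq:proper}, we also have $\langle R,R'\rangle\ge0$.  Therefore,
\begin{equation}\label{eq:R}
\|R\|^2 \ \approx \ -\langle R,R\rangle \ \le \ \langle R,R'-R\rangle
\ = \ \langle R,G-F\rangle.
\end{equation}

For the first form, \eqref{eq:R} and~\eqref{eq:CS} give
\[
\|R\|_{FG}^2 \ \lesssim \ \|R\|_{FG}\,\|G-F\|_{FG}
\ \le \ \tfrac12\,\|R\|_{FG}^2+\tfrac12\,\|G-F\|_{FG}^2\,.
\]
By~\eqref{eq:null}, this implies that $\|R\|_{FG}\approx0$.  In particular,
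\[
R\cdot G\cdot F^2 \ = \ \langle R,F\rangle_{FG} \ \approx \ 0.
\]
For the second form, \eqref{eq:R} now gives
\[
\|R\|_{FF}^2 \ \lesssim \ R\cdot G\cdot F^2-R\cdot F^3
\ \le \ R\cdot G\cdot F^2 \ \approx \ 0. \qedhere
\]
\end{proof}

\begin{lemma}[disjointness]\label{l:disjoint}
Let $G$ and $G'$ be distinct planes through a line~$F$, and let
$S:=\min(E_G,E_{G'})$.  Then $\|S\|_{FF}\approx0$.
\end{lemma}

\begin{proof}
We work with the form $\langle\cdot,\cdot\rangle_{FF}$.  As before,
$0\le S\le E_G$ implies that $\langle S,H\rangle\approx0$.  Write $E_G=S+W$
and $E_{G'}=S+W'$.  Then $W$ and $W'$ are effective, have no common
component, and
\[
G+W \ \sim \ H-S \ \sim \ G'+W'.
\]
Since $G\cup G'$ has rank~$4$, we have $\delta(G,G',F,F)=1$.  Using the
ampleness of $G,G'$ and~\eqref{eq:proper}, we get
\[
\langle H-S,H-S\rangle \ = \ \langle G+W,\,G'+W'\rangle
\ \ge \ \langle G,G'\rangle \ \approx \ 1.
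\]
On the other hand, $\langle H-S,H-S\rangle\approx1+\langle S,S\rangle$.
We conclude that $\|S\|^2\approx-\langle S,S\rangle\lesssim0$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:pencil}}\label{ss:pencil-proof}
Let $R_i:=(E_{G_i}-E_F)_+$ and $S_{ij}:=\min(E_{G_i},E_{G_j})$.  We claim
that
\begin{equation}\label{eq:pack}
\sum_{i=1}^kE_{G_i} \ \le \ E_F\,+\,\sum_{i=1}^kR_i\,+\,\sum_{i<j}S_{ij}\,.
\end{equation}
To see this, fix a prime divisor, and choose $i$ such that $E_{G_i}$ has the
largest coefficient along it.  This coefficient is at most that of
$E_F+R_i$.  For $j\ne i$, the coefficient of $E_{G_j}$ is equal to that
of~$S_{ij}$.

Now intersect~\eqref{eq:pack} with $P\cdot F^2$.  The inequality is
preserved by~\eqref{eq:mobile}.  By Lemmas~\ref{l:contain}
and~\ref{l:disjoint}, combined with \eqref{eq:CS} and~\eqref{eq:test}, the
terms with $R_i$ and $S_{ij}$ tend to zero.  Thus,
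\[
\sum_{i=1}^kP\cdot E_{G_i}\cdot F^2 \ \lesssim \ P\cdot E_F\cdot F^2
\ = \ \al_P(F)-P\cdot F^3 \ \le \ \al_P(F) \ \lesssim \ 1.
\]
By \eqref{eq:base} and the second relation in~\eqref{eq:exchange}, for each
$i$ we have
\[
\al_P(F) \ = \ P\cdot G_i\cdot F^2\,+\,P\cdot E_{G_i}\cdot F^2
\ \lesssim \ \al_P(F_i)\,+\,P\cdot E_{G_i}\cdot F^2.
\]
Averaging over $i$ completes the proof. \qed

\section{Proof of Theorem~\ref{t:perc}}\label{s:perc}

\subsection{Counting sections}\label{ss:perc-count}
It remains to start the process.  We need a test divisor of nearly full
degree, whose residual degrees on the initial lines are noticeably smaller.

\begin{lemma}[interpolation lemma]\label{l:interp}
Let $\cL$ be a set of $\ell\ge1$ lines, and let $0<s<1$ be a rational number
such that $4\ell s^3<1$.  Then there is a test divisor~$P$, such that
\[
(P\cdot H^3)^4 \ \gtrsim \ 1-4\ell s^3,
\qquad\text{and}\qquad
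\al_P(L) \ \lesssim \ 1-s \ \ \text{ for all } \ L\in\cL.
\]
\end{lemma}

\begin{proof}
For $L\in\cL$, the divisor $H-sE_L\sim(1-s)H+sL$ is ample.
By~\eqref{eq:model}, we have $H^{4-i}\cdot L^i\approx1$ for $i\le2$, and
$H^{4-i}\cdot L^i\approx0$ for $i\ge3$.  Hence
\[
\vol_X(H-sE_L) \ \approx \ 1-4s^3(1-s)-s^4 \ \ge \ 1-4s^3.
\]
Let $E:=\max_{L\in\cL}E_L$, and let $D:=H-sE$.  For sufficiently
divisible~$m$, identify $H^0\bigl(X,m(H-sE_L)\bigr)$ with the subspace of
sections of $mH$ which vanish on $msE_L$.  The intersection of these $\ell$
subspaces is $H^0(X,mD)$.  Its codimension is at most the sum of their
codimensions, which gives
\[
\vol_X(D) \ \ge \ \vol_X(H)\,-\,\sum_{L\in\cL}
\bigl(\vol_X(H)-\vol_X(H-sE_L)\bigr) \ \gtrsim \ 1-4\ell s^3.
\]
In particular, $D$ is big for large~$\nu$.

Let $P$ be the mobile divisor given by Lemma~\ref{l:mobile} with
$\eta=1/\nu$.  Then $(P\cdot H^3)^4\gtrsim1-4\ell s^3$.  Since
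$P\preceq D\le H$, this is a test divisor.  Finally, for all $L\in\cL$ we
have $P\preceq D\le H-sE_L$, and therefore
\[
\al_P(L) \ \le \ (1-s)\,H^2\cdot L^2\,+\,s\,H\cdot L^3 \ \approx \ 1-s.
\qedhere
\]
\end{proof}

\subsection{Running the percolation}\label{ss:perc-run}
Let $\ell:=|\cL_0|$ and $\la:=(j+2)/k$.  Since $\cL_j$ is nonempty, we have
$\ell\ge1$.  Suppose, contrary to the theorem, that $32\,\ell\la^2<1$.  Then
$\la<1/2$.  Let $s:=2\la$, and observe that
\begin{equation}\label{eq:cost}
4\ell s^3 \ = \ 32\,\ell\la^3 \ < \ \la.
\end{equation}
Apply Lemma~\ref{l:interp} to $\cL_0$ and~$s$, and let $P$ be the resulting
test divisor.  By Lemma~\ref{l:pencil} and induction on~$i$,
\[
\al_P(F) \ \lesssim \ 1-s+\frac ik \qquad\text{for all } \ F\in\cL_i\,.
\]
Since $\cL_j$ is $k$-abundant, Lemma~\ref{l:avg} gives
\[
0 \ \le \ P\cdot H^3 \ \lesssim \ 1-s+\frac{j+2}{k} \ = \ 1-\la.
\]
Comparing this with the lower bound in Lemma~\ref{l:interp} and letting
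$\nu\to\infty$, we obtain
\[
1-4\ell s^3 \ \le \ (1-\la)^4 \ \le \ 1-\la.
\]
This contradicts~\eqref{eq:cost}, and proves the theorem. \qed

\section{Examples and the proof of Theorem~\ref{t:main}}\label{s:ex}

\subsection{Projective spaces}\label{ss:ex-proj}
Let $N$ be the matroid of the $3$-dimensional projective space over a field
with $q$ elements, and let $k:=\lfloor q/2\rfloor$.  Let $\cL_0$ be a
\emph{spread}, i.e.\ a partition of the points into $q^2+1$ lines.  Every
other line meets $q+1$ lines of the spread, and spans $q+1$ distinct planes
with them.  Thus $\cL_1$ consists of all lines.  This set is $k$-abundant,
since every point lies on $q^2+q+1\ge2k^2$ lines.  As $N$ is realizable, the
bound in Theorem~\ref{t:perc} is tight up to a constant factor for $j=1$.

\subsection{A sparse paving matroid}\label{ss:ex-sparse}
Fix $k\ge1$, and let $K:=2k^2$.  Let the ground set be the disjoint union of
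\begin{itemize}
\item two-element sets $L_i$, for $i\in[k]$,
\item two-element sets $U_{abc}$, for $a,b\in[K]$ and $c\in[k]$,
\item single elements $y_a$ and $t_{ab}$, for $a,b\in[K]$.
\end{itemize}
Let $T_{ab}:=\{y_a,t_{ab}\}$, and consider all $4$-subsets of the form
\begin{equation}\label{eq:planes}
U_{abc}\cup L_i \qquad\text{or}\qquad U_{abc}\cup T_{ab}\,.
\end{equation}
Any two of them share at most two elements.  Indeed, if they contain the same
set~$U_{abc}$, then this set is their intersection.  Otherwise, their
intersection is contained in some $L_i$ or in some~$T_{ab}$.

Denote by $N_k$ the sparse paving matroid of rank~$4$ whose non-bases are
the sets~\eqref{eq:planes}.  It is simple, the sets $L_i$, $U_{abc}$
and~$T_{ab}$ are lines, and the sets~\eqref{eq:planes} are planes.

\begin{lemma}\label{l:example}
For $k>512$, the matroid $N_k$ has no numerical model.
\end{lemma}

\begin{proof}
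Consider the $k$-percolation starting at $\cL_0:=\{L_1,\ldots,L_k\}$.  Each
line $U_{abc}$ lies in the $k$ planes $U_{abc}\cup L_i$, where $i\in[k]$, so
$U_{abc}\in\cL_1$.  Each line $T_{ab}$ lies in the $k$ planes
$U_{abc}\cup T_{ab}$, where $c\in[k]$, so $T_{ab}\in\cL_2$.  Each of the $K$
points $y_a$ lies on the $K$ lines $T_{ab}$, so $\cL_2$ is $k$-abundant.  If
$N_k$ had a numerical model, then Theorem~\ref{t:perc} with $j=2$ would give
$k\ge k^2/512$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:ex-main}
Fix $k>512$.  By Lemmas~\ref{l:red} and~\ref{l:example}, the basis
generating polynomial of $M:=N_k^{[m]}$ is not in~$\cV$ for all large~$m$.
This proves the theorem for $d=4$.  For larger~$d$, we use the following
well-known closure property.

\begin{lemma}\label{l:closed}
Let $f\in\cV$ be of degree $d\ge2$.  Then $\partial f/\partial w_i$,
$f|_{w_i=0}$ and all positive multiples of $f$ lie in~$\cV$.
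\end{lemma}

\begin{proof}
By continuity, we may assume that $f$ is given by~\eqref{eq:vol} with ample
$\QQ$-divisors.  For the last two claims, omit $D_i$ or rescale the
divisors.  For the first claim, choose $q$ such that $qD_i$ is very ample,
and an integral $Z\in|qD_i|$.  Then $q\,\partial f/\partial w_i$ is the
polynomial~\eqref{eq:vol} for the restrictions of $D_1,\ldots,D_n$ to~$Z$.
\end{proof}

Let $M'$ be obtained from $M$ by adding $d-4$ coloops.  Then $f_M$ is
obtained from $f_{M'}$ by differentiating once in each of the new variables.
By the lemma, $f_{M'}\notin\cV$. \qed

\subsection{Proof of Corollaries~\ref{c:multi} and~\ref{c:indep}}
\label{ss:ex-cor}
Given $Y$ and~$\la$, let $D_i$ be $\la^{1/d}$ times the pullback to $Y$ of
the class of a point in the $i$-th copy of~$\PP^1$.  Then~\eqref{eq:vol} is
equal to $\sum_S\la\deg_S(Y)\prod_{i\in S}w_i$.  If Corollary~\ref{c:multi}
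were false, $f_M$ would be a limit of such polynomials, and so would lie
in~$\cV$.

For Corollary~\ref{c:indep}, differentiate $g_M$ exactly $n-d$ times
in~$w_0$, and then set $w_0=0$.  The result is $(n-d)!\,f_M$.  By
Lemma~\ref{l:closed}, we conclude that $g_M\notin\cV$. \qed

\section{Final remarks and open problems}\label{s:finrem}

\subsection{Rank three}\label{ss:finrem-three}
Matroids of rank at most~$2$ are realizable over every infinite field, so
$d=3$ is the only case of Theorem~\ref{t:main} that we leave undecided.  Our
argument depends on the comparison between the cost $\ell s^3$ in
Lemma~\ref{l:interp} and the gain~$s$.  The exponent~$3$ is the codimension
of a line in a fourfold, and we have no substitute for this on a threefold.

\begin{op}
Is there a matroid $M$ of rank~$3$ such that $f_M\notin\cV$?
\end{op}

\subsection{Smaller examples}\label{ss:finrem-small}
We did not optimize the constants, and we did not estimate the number $m$ of
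generic elements.  These elements are essential in Lemma~\ref{l:base}, which
needs $H^2\cdot F^2\approx1$, and therefore says nothing about the divisor of
a single element.  For this reason, our proof does not decide whether the
basis generating polynomial of the V\'amos matroid lies in~$\cV$.

\subsection{Supports}\label{ss:finrem-supp}
The proof uses the fact that the nonzero coefficients of $f_M$ are all equal.
It excludes a neighborhood of $f_M$ from~$\cV$, but not all polynomials with
the same support.  We do not know if the bases of every matroid form the
support of some polynomial in~$\cV$.

\subsection{Correlation inequalities}\label{ss:finrem-corr}
Let $I_1\sqcup\ldots\sqcup I_r$ be a partition of a basis~$B$, and let
$\Pr(I)$ be the probability that a uniformly random basis contains~$I$.  Huh,
Micha{\l}ek, Wang and Xiao \cite{HMWX} proved that
\[
\Pr(B) \ \le \ \Pr(I_1)\cdots\Pr(I_r)
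\]
for realizable matroids, and conjectured that this extends to all matroids.
They derive it from an inequality for volume polynomials, so a positive
answer to Question~\ref{q:main} would have implied their conjecture.
Theorem~\ref{t:main} rules out this approach.  It does not decide the
conjecture itself.

\end{document}
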